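\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\oW}{\overline{W}}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Closed symplectic manifolds without Calabi\\ or stable quasi-morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Function theory on a closed symplectic manifold draws on
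two kinds of quasi-morphisms on the universal cover of the
Hamiltonian group: Calabi quasi-morphisms and stable ones. We show
that neither need exist. A torus with an irrational linear
symplectic form carries no Calabi quasi-morphism. The simplest
example is the product of two 2-tori of areas $1$ and $\sqrt2$. If
the dimension of the irrational torus is large enough, then every
stable homogeneous quasi-morphism vanishes. This follows from a
classical counterpart of Gleason's theorem: on such a torus, the
mean value is the only invariant symplectic quasi-state which obeys
a Poisson bracket inequality. The results persist after taking the
product with any closed symplectic manifold.
\end{abstract}

\section{Introduction and main results}

\subsection{The existence problem}

Let $(M,\omega)$ be a closed connected symplectic manifold. A
functional $\zeta:C^0(M)\to\R$ is called a {\it symplectic
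quasi-state} if it is monotone, satisfies $\zeta(1)=1$, and is linear
on the span of any two Poisson commuting smooth functions. The mean
value $\mean F$ with respect to the Liouville probability measure
$\vol$ is an obvious example. Non-linear examples were found by Entov
and Polterovich \cite{EP-qmm,EP-qst}. They come from {\it stable
Calabi quasi-morphisms} on the universal cover $\cG(M)$ of
$\Ham(M,\omega)$; the definitions are recalled in
Section~\ref{subsec-prelim}. Entov, Polterovich and Zapolsky
\cite[Theorem 1.4]{EPZ} proved that the quasi-state of any stable
quasi-morphism with defect $C$ satisfies
\begin{equation}\label{eq-EPZ}
\Pi(F,G):=|\zeta(F+G)-\zeta(F)-\zeta(G)|\le\sqrt{2C\,\|\{F,G\}\|}\,,
\end{equation}
where $\|\cdot\|$ is the uniform norm. This inequality has become a
basic tool of function theory on symplectic manifolds, see
\cite{Ent,PR}.

Which manifolds carry such quasi-morphisms? The original construction
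works when the quantum homology, possibly deformed, has a field as a
direct summand. This covers toric manifolds and blow-ups, among
others \cite{EP-qmm,Ost,Ush,FOOO}. But the failure of this condition
does not exclude other constructions. Py \cite{Py1,Py2} found Calabi
quasi-morphisms on all closed surfaces of positive genus, and
Lagrangian links give further stable quasi-morphisms \cite{CGHMS,PS}.
Moreover, for {\it every} closed $M$ the group $\cG(M)$ carries a
partial Calabi quasi-morphism (see \cite{Ent}) and a non-zero
homogeneous quasi-morphism \cite{She}. The non-existence results
known to us \cite{Kot,Zap} concern open manifolds of infinite volume.

In this paper we give what appear to be the first closed symplectic
manifolds with no Calabi quasi-morphism (Theorem~\ref{thm-calabi}),
and the first with no non-zero stable quasi-morphism
(Theorem~\ref{thm-stable}). The obstruction is arithmetic, and the
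proofs use no Floer theory.

\subsection{Preliminaries on quasi-morphisms}\label{subsec-prelim}

Our signs are those of \cite{EPZ}: for $\omega=dp\wedge dq$,
Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$,
and $\{q,p\}=1$. A Hamiltonian $H_t$, $t\in[0,1]$, generates an
element $\phi_H\in\cG(M)$. Put
\[
\Cal(H)=\int_0^1\mean{H_t}\,dt .
\]
An open set $U\subset M$ is {\it displaceable} if some Hamiltonian
diffeomorphism moves it off its closure.

A function $\mu:\cG(M)\to\R$ is a {\it quasi-morphism} if its {\it
defect}
\[
C=\sup_{\phi,\psi}|\mu(\phi\psi)-\mu(\phi)-\mu(\psi)|
\]
is finite. All our quasi-morphisms are assumed to be {\it
homogeneous}, that is, $\mu(\phi^k)=k\mu(\phi)$ for $k\in\Z$. In
particular, they are invariant under conjugation. We say that $\mu$
is
\begin{itemize}
\item {\it Calabi}, if $\mu(\phi_H)=\Cal(H)$ whenever all $H_t$ are
supported in a compact subset of one displaceable open set $U$;
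\item {\it stable}, if for all $F,G$ with $\mean{F_t}=\mean{G_t}=0$
\begin{equation}\label{eq-stable}
\int_0^1\min_M(F_t-G_t)\,dt\le\mu(\phi_G)-\mu(\phi_F)
\le\int_0^1\max_M(F_t-G_t)\,dt .
\end{equation}
\end{itemize}
The first definition is that of \cite{EP-qmm}, up to a constant
factor. Homogeneity is no restriction there, because homogenization
preserves the Calabi identity. The second definition is that of
\cite{EPZ}. Note that $\mu=0$ is stable.

If $\mu$ is stable, then by \cite{EPZ} the formula
\begin{equation}\label{eq-zeta}
\zeta(F)=\mean F-\mu(\phi_F)
\end{equation}
defines a symplectic quasi-state satisfying \eqref{eq-EPZ}. (The
normalization of the total volume made in \cite{EPZ} is removed by
rescaling $\omega$ and $\mu$.) This quasi-state is {\it invariant}:
$\zeta(F\circ\psi)=\zeta(F)$ for all $\psi\in\Ham(M,\omega)$.

\subsection{Non-existence of Calabi quasi-morphisms}

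An {\it irrational torus} is a torus $\T=\R^{2n}/\Z^{2n}$ with a
linear symplectic form which is not a real multiple of a form with
integer coefficients. Necessarily $n\ge2$, and for $n\ge 2$ almost
every linear form is irrational. Throughout the paper $X$ denotes a
closed connected symplectic manifold, which may be a point.

\begin{thm}\label{thm-calabi}
Let $\T$ be an irrational torus and let $M=\T\times X$. Then $\cG(M)$
carries no Calabi quasi-morphism. For $M=\T$ this remains true when
the Calabi identity is required only for those displaceable sets on
which $\omega$ is exact.
\end{thm}

No continuity of the quasi-morphism is assumed. By the second
statement, the group $\Ham(\T)$ itself has no Calabi quasi-morphism
in the sense of \cite{EP-qmm}. The theorem is proved in
Section~\ref{subsec-pf-calabi}.

\begin{exam}\label{ex-four}
The mechanism can be seen on the 4-torus with the form
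\[
\omega_\lambda=dp_1\wedge dq_1+\lambda^{-1}dp_2\wedge dq_2 .
\]
For coprime integers $a,b$, the circle-valued functions $x=q_1+q_2$
and $y=ap_1-bp_2$ satisfy $\{x,y\}=a-b\lambda=:\epsilon$. If
$\lambda$ is irrational, $\epsilon$ can be made positive and
arbitrarily small. Then $(x,y)$ is a Poisson map onto a 2-torus of
area $1/\epsilon$. A Calabi quasi-morphism with defect $C$ on the
4-torus would thus induce one with defect at most $\epsilon C$ on the
2-torus of area $1$. As $\epsilon\to0$, this contradicts the
perfectness of the Hamiltonian group.

Both factors of this 4-torus do carry Calabi quasi-morphisms
\cite{Py2}. Hence their existence is not inherited by products.
\end{exam}

The same Poisson maps have a consequence for partitions of unity. In
\cite[Theorem 1.7]{EPZ} a stable Calabi quasi-morphism is used to
bound from below the Poisson brackets of a partition of unity with
displaceable supports, in terms of the number of functions alone. For
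more general manifolds, including all tori, \cite[Theorem 1.8]{EPZ}
gives a bound which also depends on a displaceable set dominating the
supports. This dependence cannot be removed.

\begin{prop}\label{prop-part}
Let $M$ be as in Theorem~\ref{thm-calabi}. There is $l\in\N$ such that
$M$ admits partitions of unity $f_1,\dots,f_l$ with displaceable
supports and with $\max_{i,j}\|\{f_i,f_j\}\|$ arbitrarily small.
\end{prop}

\subsection{Non-existence of stable quasi-morphisms}

A stable quasi-morphism need not be Calabi, as the examples of
\cite{CGHMS,PS} show. Its non-linearity may be visible only at a very
small scale, and then the argument of Example~\ref{ex-four} does not
detect it. Our main result excludes this possibility in high
dimensions.

\begin{thm}\label{thm-stable}
There is an absolute constant $n_0$ with the following property. Let
$\T$ be an irrational torus of dimension at least $2n_0$ and let
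$M=\T\times X$. Then every stable homogeneous quasi-morphism on
$\cG(M)$ vanishes identically.
\end{thm}

We deduce this from a statement about quasi-states. Call a symplectic
quasi-state {\it bracket-continuous} if $\Pi(F_j,G_j)\to0$ for all
uniformly bounded sequences of smooth functions with
$\|\{F_j,G_j\}\|\to0$. Inequality \eqref{eq-EPZ} implies this
property.

\begin{thm}\label{thm-gleason}
Let $M$ be as in Theorem~\ref{thm-stable}. The mean value is the only
invariant bracket-continuous symplectic quasi-state on $M$.
\end{thm}

By Gleason's theorem \cite{Gle}, quantum quasi-states are linear once
the Hilbert space has dimension at least three. For this reason the
existence of non-linear symplectic quasi-states is known as the
anti-Gleason phenomenon in classical mechanics \cite{Ent}.
Theorem~\ref{thm-gleason} exhibits closed phase spaces on which this
phenomenon does not occur within the class of quasi-states just
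described. The two theorems are proved in
Sections~\ref{subsec-pf-gleason} and~\ref{subsec-pf-stable}.

\subsection{A local test for linearity}

The passage from large scales to small ones is provided by the next
theorem, which has nothing to do with tori. It says that in high
dimensions three fixed test functions control an invariant
quasi-state from below.

\begin{thm}\label{thm-local}
There exist $m\in\N$, an open ball $\B\subset\R^{2m}$, and non-zero
non-negative functions $u_1,u_2,u_3\in C^0_c(\B)$ with the following
property. Let $M$ be a closed connected symplectic manifold which
contains the symplectic product $\B\times X$ as an open subset, and
regard the $u_i$ as functions on $M$. Let $\zeta$ be an invariant
symplectic quasi-state on $M$, and put $r_i=\zeta(u_i)/\mean{u_i}$.
Then
\[
\zeta(F)\ge\Big(2r_1-\frac{r_2+r_3}{2}\Big)\mean F
\qquad\text{for all non-negative }F\in C^0(M).
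\]
\end{thm}

No such statement holds with $m=1$. Indeed, the link quasi-states on
the sphere \cite{CGHMS} converge to the mean value, although each of
them vanishes on functions supported in sufficiently small discs.

The proof starts from a familiar fact: the region under the graph of
a Hamiltonian is essentially determined by the homotopy class of its
flow (compare \cite{LM}). Hence a relation between flows produces a
packing, and a packing produces an inequality for $\zeta$. Edtmair
\cite{Edt} has used the perfectness of Hamiltonian groups in a related
way for packing problems. We run one two-dimensional relation in $k$
coordinates simultaneously. This bounds the change of a suitable
density of $\zeta$ over the range of scales $[v/k,v]$ by its change
over $[v,\Lambda v]$, with constants independent of $k$. For large
$k$, summation over all scales gives the theorem.

\bigskip
\noindent{\sc Organization of the paper:} In Section~\ref{sec-proofs}
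we prove the results on tori, assuming Theorem~\ref{thm-local}. That
theorem is proved in Section~\ref{sec-local}. Two auxiliary
statements are postponed to Section~\ref{sec-aux}.
Section~\ref{sec-disc} describes what remains open.

\section{Proofs}\label{sec-proofs}

\subsection{Large Poisson quotients}

We use the following consequence of Ratner's orbit closure theorem
\cite{Rat}. It was established, and applied to symplectic packings,
by Entov and Verbitsky \cite[Theorem 9.8]{EV}; see also \cite{Han}.

\begin{quote}
{\it If $\omega$ is an irrational linear symplectic form on
$\R^{2n}/\Z^{2n}$, then its $SL(2n,\Z)$-orbit is dense in the set of
linear forms $\omega'$ with $(\omega')^n=\omega^n$.}
\end{quote}

\begin{lemma}\label{lem-quot}
Let $M=\T\times X$, where $\T$ is an irrational torus of dimension
$2n$. Let $1\le m<n$, and let $\Omega$ be a linear symplectic form on
$\T^{2m}=\R^{2m}/\Z^{2m}$. Then there exist positive numbers
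$\epsilon_j\to0$, linear symplectic forms $\Omega_j\to\Omega$, and
Poisson maps
\[
P_j:(M,\epsilon_j\omega)\to(\T^{2m},\Omega_j)
\]
with the following properties.
\begin{itemize}
\item[(i)] $P_j$ pushes $\vol$ forward to the Lebesgue measure. The
preimage of an embedded ball $B$ is a symplectic product
$B\times X_j$, where $X_j$ is the product of $X$ and a torus of
dimension $2n-2m$.
\item[(ii)] The assignment $H\mapsto H\circ P_j$ induces a
homomorphism
$\cG(\T^{2m},\Omega_j)\to\cG(M,\epsilon_j\omega)=\cG(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
The maps will factor through the projection to $\T$, so we may assume
that $X$ is a point. Put $\epsilon_j=1/j$. Choose a linear form
$\Omega'$ on $\T^{2n-2m}$ such that
$\epsilon_j^{-1}\Omega\oplus\Omega'$ has the same top exterior power
as $\omega$. After a change of integral coordinates, $\omega$ is as
close to this form as we wish. The Poisson brackets of the first $2m$
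coordinates with respect to $\epsilon_j\omega$ are then constants, as
close as we wish to those given by $\Omega$. They define $\Omega_j$,
and $P_j$ is the projection to these coordinates.

The subspace $\ker dP_j$ is symplectic, and $dP_j$ maps its symplectic
complement isomorphically onto $(\R^{2m},\Omega_j)$. Put
$X_j=\ker P_j$. Translating $X_j$ along the complement gives a
symplectic covering $\R^{2m}\times X_j\to(M,\epsilon_j\omega)$ which
lies over $\R^{2m}\to\T^{2m}$. This proves (i). On this covering, the
flow of $H\circ P_j$ is the product of the lifted flow of $H$ and the
identity of $X_j$. Homotopies with fixed end-points lift in the same
way, which proves (ii).
\end{proof}

Note that the flow of $H\circ P_j$ with respect to $\epsilon_j\omega$
is the flow of $\epsilon_j^{-1}H\circ P_j$ with respect to $\omega$,
and that
\begin{equation}\label{eq-bracket}
\{F\circ P_j,G\circ P_j\}_\omega
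=\epsilon_j\,\{F,G\}_{\Omega_j}\circ P_j .
\end{equation}

\subsection{Proof of Theorem \ref{thm-calabi} and
Proposition \ref{prop-part}}\label{subsec-pf-calabi}

Apply Lemma~\ref{lem-quot} with $m=n-1$ and the standard form
$\Omega$. Fix $r>0$ so small that all Euclidean balls of radius $2r$
in $\T^{2m}$ are embedded, and are displaceable for every linear form
close to $\Omega$. For large $j$ their preimages under $P_j$ are
displaceable in $M$. Fix a partition of unity $\chi_1,\dots,\chi_l$ on
$\T^{2m}$ with supports in balls of radius $r$. By
\eqref{eq-bracket}, the functions $\chi_i\circ P_j$ prove
Proposition~\ref{prop-part}. We turn to the theorem.

\medskip
\noindent{\sc Step 1: A relation on $(\T^{2m},\Omega)$.} We first
recall the usual fragmentation formula. Given a Hamiltonian $L$, put
$L^i=(\chi_1+\dots+\chi_i)L$ and $L^0=0$, and let $f^i_t$ be the flow
of $L^i$. Then
\begin{equation}\label{eq-frag}
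\phi_L=\phi_{G^1}\cdots\phi_{G^l},\qquad
G^i_t=(\chi_iL_t)\circ f^{i-1}_t,\qquad
\sum_i\Cal(G^i)=\Cal(L).
\end{equation}
If $L$ is $C^2$-small, then $G^i$ is supported near $\supp\chi_i$.

In particular, $\cG(\T^{2m},\Omega)$ is generated by the elements
$\phi_H$ with $H$ supported in a ball of radius $r$. The inverse of
such an element is of the same kind, with the opposite value of
$\Cal$. We claim that among these elements there is a relation
\begin{equation}\label{eq-rel}
\phi_{H^1}\cdots\phi_{H^N}=1\qquad\text{with}\qquad
\alpha:=\sum_i\Cal(H^i)\ne0 .
\end{equation}
Otherwise $\Cal$ would extend to a non-zero homomorphism
$\cG(\T^{2m},\Omega)\to\R$. This is impossible, since the group is
perfect by Banyaga's theorem \cite{Ban}.

\medskip
\noindent{\sc Step 2: Perturbing the form.} Let $K$ be a smooth
concatenation of the Hamiltonians in \eqref{eq-rel}. With respect to
$\Omega$ it generates a contractible loop. Hence there is a smooth
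family $K^s$, $s\in[0,1]$, of Hamiltonians generating loops, with
$K^0=0$ and $K^1=K$.

Let $\eta_j\in\cG(\T^{2m},\Omega_j)$ be the product in \eqref{eq-rel},
with all flows taken with respect to $\Omega_j$. It is represented by
the path whose value at $s$ is the time-one map of $K^s$ with respect
to $\Omega_j$. As $j\to\infty$, this path converges in $C^\infty$ to
the constant path. So its Hamiltonian $L$, normalized by
$\mean{L_s}=0$, tends to $0$ in $C^\infty$. Apply \eqref{eq-frag} to
$L$ and move the $l$ factors to the other side. For all large $j$ we
obtain a relation in $\cG(\T^{2m},\Omega_j)$ with $N+l$ factors. Each
factor is generated by a Hamiltonian supported in a ball of radius
$2r$, and the values of $\Cal$ add up to $\alpha$.

\medskip
\noindent{\sc Step 3: Lifting.} Lift this relation to $\cG(M)$. A
factor $\phi_H$ becomes the element generated, with respect to
$\omega$, by $\widetilde H=\epsilon_j^{-1}H\circ P_j$. This
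Hamiltonian is supported in a displaceable set, and
$\Cal(\widetilde H)=\epsilon_j^{-1}\Cal(H)$. A Calabi quasi-morphism
with defect $C$ would therefore satisfy
\[
|\alpha|/\epsilon_j\le(N+l)\,C
\]
for all large $j$, which is absurd.

Finally, let $M=\T$. Then $\widetilde H$ is supported in a
displaceable set $B\times X_j$, where $X_j$ is a 2-torus. Let $y$ be a
circle-valued coordinate on $X_j$, and write $1=\chi(y)+\chi'(y)$,
where $\chi$ and $\chi'$ are supported in arcs. The flow $f_t$ of
$\chi(y)\widetilde H_t$ preserves $B\times X_j$ and $y$. As in
\eqref{eq-frag}, $\phi_{\widetilde H}$ is the product of the elements
generated by $\chi(y)\widetilde H_t$ and by
$(\chi'(y)\widetilde H_t)\circ f_t$. Each of these Hamiltonians is
supported in the product of $B$ and an annulus, where $\omega$ is
exact. Thus the Calabi identity on exact displaceable sets already
gives
\begin{equation}\label{eq-defect}
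|\alpha|/\epsilon_j\le2(N+l)\,C ,
\end{equation}
and we reach the same contradiction. \qed

\subsection{Proof of Theorem \ref{thm-gleason}}
\label{subsec-pf-gleason}

Let $m$, $\B$ and $u_i$ be as in Theorem~\ref{thm-local}, and put
$n_0=m+1$. Let $\Omega$ be so large a multiple of the standard form
that a linear symplectic map $\iota$ embeds the closure of $\B$ into
$(\T^{2m},\Omega)$. Apply Lemma~\ref{lem-quot}. Given an invariant
bracket-continuous quasi-state $\zeta$ on $M$, put
\[
\zeta^j(F)=\zeta(F\circ P_j),\qquad F\in C^0(\T^{2m}).
\]

We claim that $\zeta^j(F)\to\mean F$ for every $F$. The functionals
$\zeta^j$ are 1-Lipschitz in the uniform norm, so it suffices to
identify the pointwise limit $\zeta^\infty$ of any convergent
subsequence. By \eqref{eq-bracket} and bracket-continuity,
$\zeta^\infty$ is linear. Hence it is a probability measure. Each
$\zeta^j$ is invariant under Hamiltonian flows of $\Omega_j$, since
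these lift to $M$. The flow of a fixed Hamiltonian with respect to
$\Omega_j$ converges uniformly to its flow with respect to $\Omega$.
So $\zeta^\infty$ is invariant under $\Ham(\T^{2m},\Omega)$, and must
be the Lebesgue measure. This proves the claim.

For large $j$ choose linear symplectic embeddings
$\iota_j:\B\to(\T^{2m},\Omega_j)$ converging to $\iota$. They give
open symplectic embeddings of $\B\times X_j$ into
$(M,\epsilon_j\omega)$. Rescaling the form changes neither $\vol$ nor
the notion of an invariant symplectic quasi-state, so
Theorem~\ref{thm-local} applies. The functions
$u_i\circ\iota_j^{-1}$, extended by zero, converge uniformly. By the
claim, the three ratios $r_i$ tend to $1$ as $j\to\infty$. Therefore
$\zeta(F)\ge\mean F$ for all $F\ge0$. Adding constants, we get the
same for all $F$, and replacing $F$ by $-F$ gives
$\zeta(F)=\mean F$. \qed

\subsection{Proof of Theorem \ref{thm-stable}}
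\label{subsec-pf-stable}

Let $\mu$ be stable. By \eqref{eq-EPZ} and
Theorem~\ref{thm-gleason}, the quasi-state \eqref{eq-zeta} is the mean
value. Thus $\mu(\phi_F)=0$ for every autonomous $F$.

Let $H_t$ be any Hamiltonian with $\mean{H_t}=0$. Fix $\delta>0$ and
$A\ge\max|H|$. Choose finitely many smooth functions $0\le\chi_i\le1$
with small, pairwise disjoint supports and with $\sum\mean{\chi_i}$
close to $1$. Pick $x_i\in\supp\chi_i$ and put
\[
G_t=-A+\sum_i\big(H_t(x_i)+A-\delta\big)\chi_i .
\]
For a fine enough choice we have $G_t\le H_t$ and
$\mean{G_t}\ge-3\delta$. The functions $\chi_i$ commute, so $\phi_G$ is
also generated by the autonomous Hamiltonian $\int_0^1G_t\,dt$. Hence
$\mu(\phi_G)=0$, and \eqref{eq-stable} gives
\[
\mu(\phi_H)\le\int_0^1\max_M\big(G_t-\mean{G_t}-H_t\big)\,dt\le3\delta .
\]
So $\mu\le0$ on $\cG(M)$. Since $\mu(\phi^{-1})=-\mu(\phi)$, it follows
that $\mu=0$. \qed

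\section{Quasi-states on products with a disc}\label{sec-local}

In this section $\zeta$ is an invariant symplectic quasi-state on a
closed connected manifold $M$. We work with its quasi-measure
\cite{Aar}, defined on open sets $O\subset M$ by
\[
\tau(O)=\sup\{\zeta(f):\ f\in C_c^\infty(O),\ 0\le f\le1\}.
\]
It has the following standard properties, which are verified in
Section~\ref{subsec-aux-tau}.
\begin{itemize}
\item[(Q1)] $\tau$ is monotone and invariant under $\Ham(M,\omega)$.
The number $\tau(O)$ is the supremum of $\tau(O')$ over open sets
$O'\Subset O$. For disjoint open sets,
$\tau(\bigsqcup O_i)\ge\sum\tau(O_i)$.
\item[(Q2)] Let $\Phi:O\to\R^d$ be a smooth map with Poisson commuting
components, which is proper as a map to a locally closed set
$Q\subset\R^d$. Then there is a finite Borel measure $\nu$ on $Q$ such
that
\[
\zeta(g\circ\Phi)=\int g\,d\nu,\qquad \tau(\Phi^{-1}(Q'))=\nu(Q')
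\]
for all continuous $g$ on $Q$ vanishing at infinity and all relatively
open $Q'\subset Q$. Here $g\circ\Phi$ is extended by zero.
\end{itemize}

\subsection{Averaging over discs}

For $z\in\R^2$ put $\rho(z)=\pi|z|^2$. Functions of $\rho$ are called
{\it radial}. Let $D(x)=\{\rho<x\}$ be the disc of area $x$, and let
$D=D(10)$. Assume that $M$ contains a symplectic product $D\times Y$
as an open subset, where $Y$ is connected and possibly non-compact.

We will often extend a compactly supported Hamiltonian isotopy of one
factor of a product to $M$, over a given compact subset of the other
factor. This is done by multiplying the Hamiltonian by a cut-off
function on the other factor.

For $0<v<10$ consider the function
\[
\theta_v=2v^{-2}\max(v-\rho,0),
\]
whose integral over $D$ is $1$. Put
\[
\zeta_v(F)=\zeta(\theta_v\otimes F),\qquad F\in C^0_c(Y).
\]
This functional is monotone, continuous in the uniform norm, and
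invariant under the group $\Ham_c(Y)$ generated by compactly supported
Hamiltonians. It is linear on commuting smooth functions, as one sees
by approximating $\theta_v$ by smooth functions.

For an open set $U\Subset Y$ and a non-negative $F\in C_c^\infty(Y)$
put
\[
\sigma_x(U)=\tau(D(x)\times U),\qquad
\sigma_x(F)=\int_0^\infty\sigma_x(\{F>t\})\,dt .
\]
Property (Q2) for the map $(\rho,F)$ on $D\times\{F>0\}$ shows that
\begin{equation}\label{eq-layer}
\zeta(W\otimes F)=\int_0^\infty\!\!\int_0^\infty
\tau\big(\{W>s\}\times\{F>t\}\big)\,ds\,dt
\end{equation}
for every non-negative radial $W\in C^0_c(D)$. In particular,
\begin{equation}\label{eq-average}
\zeta_v(F)=\frac2{v^2}\int_0^v\sigma_x(F)\,dx .
\end{equation}
We define $\zeta_v(U)$ by the same formula, with $U$ in place of $F$.

\begin{lemma}\label{lem-mono}
Let $U$ and $F$ be as above.
\begin{itemize}
\item[(i)] If an open set $\Delta\subset D$ of area $x$ is
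diffeomorphic to a disc, then $\tau(\Delta\times U)=\sigma_x(U)$.
\item[(ii)] The function $v\mapsto\zeta_v(U)$ is non-decreasing, and
$\sigma_x(U)\ge x\,\zeta_v(U)$ for $x\ge v$. The same holds with $F$ in
place of $U$.
\item[(iii)] Let $W\in C^0_c(D)$ be radial and non-negative, with
$\int W=1$. If all non-empty sets $\{W>s\}$, $s>0$, are annuli of area
at least $v$, then $\zeta(W\otimes F)\ge\zeta_v(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Exhaust $\Delta$ by smooth closed discs. Each of them is carried to a
round disc of the same area by an element of $\Ham_c(D)$. So (i)
follows from (Q1).

The disc $D(v)$ contains disjoint open sectors of areas $x$ and $v-x$.
Hence $\sigma_x(U)+\sigma_{v-x}(U)\le\sigma_v(U)$. Integrating in $x$,
we get
\[
2\int_0^v\sigma_x(U)\,dx\le v\,\sigma_v(U).
\]
This says that $\sigma_v(U)\ge v\,\zeta_v(U)$. It also says that the
locally Lipschitz function $\zeta_v(U)$ has non-negative derivative
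almost everywhere. This proves (ii) for $U$, and integration over the
sets $\{F>t\}$ proves it for $F$.

An annulus slit along a radius is a disc of the same area. So (iii)
follows from \eqref{eq-layer}, (i) and (ii).
\end{proof}

By approximation, the monotonicity of $\zeta_v(F)$ in $v$ and
statement (iii) hold for all non-negative $F\in C^0_c(Y)$.

\subsection{Regions under graphs}

Fix a non-negative $\beta\in C_c^\infty((0,1))$ with $\int\beta=1$,
and put $\beta_j(q)=\beta(q-j+1)$.

Let $w\in C_c^\infty(Y)$ be non-negative, and let $N\in\N$. Let
$K_\lambda(y,q)$, $\lambda\in[0,1]$, be a smooth family of functions
on $Y\times\R$ which vanish for $q$ outside a compact subset of
$(0,N)$. Assume that all $K_\lambda(\cdot,q)$ Poisson commute with
$w$. Regard $K$ as a Hamiltonian on $\R^2(p,q)\times Y$, with time
$\lambda$. Over $\{w>0\}$ its flow is defined for all $\lambda$. It
preserves $w$ and $q$, and commutes with translations in $p$. So the
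time-one map takes the hypersurface $\{p=0\}$ to a graph
\[
\{p=E(y,q)\}.
\]
We call $E$ the {\it height function} of $K$.

\begin{prop}\label{prop-graph}
Let $F_1,\dots,F_N\in C^\infty(Y)$ commute with $w$. Suppose that over
$\{w>0\}$
\[
|\partial_qK_\lambda|\le b,\qquad|\beta_j(q)F_j(y)|\le b,\qquad
E(y,q)\ge\sum_{j=1}^N\beta_j(q)F_j(y)-e ,
\]
where $0\le e\le b$ and $S:=5Nb\le1$. Then for $0<v\le b$
\begin{equation}\label{eq-graph}
\sum_{j=1}^N\zeta_v(wF_j)\le
Ne\,\zeta_v(w)+3S\big(\zeta_S(w)-\zeta_v(w)\big).
\end{equation}
\end{prop}

\begin{proof}
{\sc Step 1.} Embed the rectangle
$\mathcal R=\{0<q<N,\ 0<p<10/N\}$ symplectically into $D$, by taking
$\rho=Np$ and the polar angle $2\pi q/N$. Note that $10/N\ge50b$. Fix
$s\in[4b,5b]$ and $t>0$, and put $U=\{w>t\}$.

Multiply $K$ by two cut-off functions. The first is a function of $p$
which equals $1$ on $[2b,7b]$ and has compact support in $(0,10/N)$.
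The second is a function of $w$ which equals $1$ for $w\ge t$ and
vanishes for $w$ near $0$. The resulting Hamiltonian has compact
support in $\mathcal R\times Y$, and its flow preserves
$\mathcal R\times U$. Along the flow of $K$ we have $|\dot p|\le b$.
So the cut-offs do not affect the trajectories which start on
$\{p=s\}$ over $U$. Therefore the time-one map takes the subset
$\{p<s\}$ of $\mathcal R\times U$ onto the subset
\[
O=\{p<s+E(y,q)\}\subset\mathcal R\times U .
\]
By invariance and Lemma~\ref{lem-mono}(i), $\tau(O)=\sigma_{Ns}(U)$.

\medskip
\noindent{\sc Step 2.} Subdivide the real line into open intervals
$I=(a_I,a_I')$ of length less than $b/\max\beta$. Put
$U_{j,I}=U\cap\{F_j\in I\}$, and consider only those pairs $(j,I)$ for
which this set is non-empty. For such a pair,
$s-e+\beta_j(q)a_I>b\ge v$. Hence
\[
\Delta_{j,I}=\{j-1<q<j,\ \ 0<p<s-e+\beta_j(q)a_I\}
\]
is a disc of area $s-e+a_I\ge v$. The sets
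$\Delta_{j,I}\times U_{j,I}$ are pairwise disjoint and lie in $O$. By
(Q1) and Lemma~\ref{lem-mono},
\begin{equation}\label{eq-pack}
\sigma_{Ns}(U)\ge\sum_{j,I}(s-e+a_I)\,\zeta_v(U_{j,I}).
\end{equation}

Apply (Q2) to the map $(\rho,w,F_j)$ on $D\times\{w>0\}$. Multiply the
resulting measure by $\theta_v$ and project it to the last two
coordinates. We obtain a measure $\nu_j$, carried by a bounded subset
of $(0,\infty)\times\R$, such that
\[
\zeta_v(U_{j,I})=\nu_j\big((t,\infty)\times I\big),\qquad
\zeta_v(w)=\int\xi\,d\nu_j,\qquad
\zeta_v(wF_j)=\int\xi\eta\,d\nu_j .
\]
Here $(\xi,\eta)$ are the coordinates on $(0,\infty)\times\R$. Refine
the subdivision, avoiding the atoms of the distributions of $\eta$.
In the limit \eqref{eq-pack} becomes
\[
\sigma_{Ns}(\{w>t\})\ge\sum_j\int_{\xi>t}(s-e+\eta)\,d\nu_j .
\]
Integration over $t>0$ gives
\begin{equation}\label{eq-pack2}
\sigma_{Ns}(w)\ge N(s-e)\,\zeta_v(w)+\sum_j\zeta_v(wF_j).
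\end{equation}

\medskip
\noindent{\sc Step 3.} Put $\Gamma=\sum_j\zeta_v(wF_j)-Ne\,\zeta_v(w)$
and $\varphi(x)=\sigma_x(w)-x\,\zeta_v(w)$. By \eqref{eq-pack2},
$\varphi\ge\Gamma$ on $[4S/5,S]$. By Lemma~\ref{lem-mono}(ii),
$\varphi\ge0$ on $[v,S]$. By \eqref{eq-average}, the integral of
$\varphi$ over $[0,v]$ vanishes. Hence
\[
\frac S5\,\Gamma\le\int_0^S\varphi(x)\,dx
=\frac{S^2}2\big(\zeta_S(w)-\zeta_v(w)\big),
\]
which implies \eqref{eq-graph}.
\end{proof}

\subsection{The limit of small discs}

Note that the mean value $\mean{\theta_v\otimes F}$ does not depend on
$v$.

\begin{prop}\label{prop-limit}
There is a constant $c\ge0$ such that
\begin{itemize}
\item[(i)] $\lim_{v\to0}\zeta_v(F)=c\,\mean{\theta_1\otimes F}$ for all
$F\in C_c^\infty(Y)$;
\item[(ii)] $\zeta(H)\ge c\,\mean H$ for all non-negative
$H\in C^0(M)$.
\end{itemize}
\end{prop}

\begin{proof}
For $F\ge0$ the limit $\zeta_0(F)$ exists by
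Lemma~\ref{lem-mono}(ii). A general $F$ is the difference of the
commuting non-negative functions $F+\|F\|w$ and $\|F\|w$, where
$w\ge0$ equals $1$ near $\supp F$. So the limit exists for all $F$.

To see that $\zeta_0$ is additive, take $F_1,F_2,F_3\in C^\infty_c(Y)$
with sum zero, and take $w$ equal to $1$ near their supports. Put
$N=3$ and
\[
K(y,q)=-v\sum_{j=1}^3F_j(y)\int_0^q\beta_j .
\]
This function vanishes for $q$ outside a compact subset of $(0,3)$.
Along its flow $\dot p=v\sum\beta_j(q)F_j(y)$, while $y$ moves by
$O(v)$ in unit time. Hence the height function is
\[
E=\sum_j\beta_j\cdot vF_j+O(v^2).
\]
For a suitable constant $A\ge1$ and all small $v$,
Proposition~\ref{prop-graph} applies to the functions $vF_j$ with
$b=Av$ and $e=Av^2$. After division by $v$ it gives
\[
\sum_j\zeta_v(F_j)\le3Av\,\zeta_v(w)
+45A\big(\zeta_{15Av}(w)-\zeta_v(w)\big).
\]
The right-hand side tends to $0$ with $v$. So $\sum\zeta_0(F_j)\le0$,
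and changing the signs of the $F_j$ gives equality.

Thus $\zeta_0$ is a positive linear functional, that is, a Radon
measure on $Y$. It is invariant under $\Ham_c(Y)$, and hence under
local translations in Darboux charts. Since $Y$ is connected,
$\zeta_0$ is a constant multiple of the volume. This proves (i).

Let $\Delta\subset D$ be a disc of area $x$, and let $U\Subset Y$ be
open. For $F\in C^\infty_c(U)$ with $0\le F\le1$,
Lemma~\ref{lem-mono} gives
$\tau(\Delta\times U)\ge\sigma_x(F)\ge x\,\zeta_0(F)$. Taking the
supremum over $F$, we get
\[
\tau(\Delta\times U)\ge c\vol(\Delta\times U).
\]
In particular, this bound holds for all small cubes in a product
Darboux chart of $D\times Y$. Finitely many Hamiltonian images of this
chart cover $M$. So any open set $O\subset M$ can be filled, up to
arbitrarily small volume, by finitely many disjoint Hamiltonian images
of such cubes. By (Q1), $\tau(O)\ge c\vol(O)$. Finally, (Q2) gives
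$\zeta(H)=\int_0^\infty\tau(\{H>t\})\,dt$ for smooth $H\ge0$, and (ii)
follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-local}}

We need the following two-dimensional statement. It is proved in
Section~\ref{subsec-aux-annulus}.

\begin{lemma}\label{lem-annulus}
Let $A=\{a<\rho<a'\}$ be an annulus, and let $f\in C_c^\infty(A)$ have
integral zero. Then there exist $G_1,\dots,G_l\in C_c^\infty(A)$,
$\psi_1,\dots,\psi_l\in\Ham_c(A)$, and a Hamiltonian $K_\lambda(y,q)$
with compact support in $A\times(0,N)$, $N=2l+1$, whose height
function is $\sum_{j=1}^N\beta_jF_j$, where
\[
(F_1,\dots,F_N)=
(f,\ G_1,\,-G_1\circ\psi_1,\ \dots,\ G_l,\,-G_l\circ\psi_l).
\]
\end{lemma}

The integer $k\ge2$ will be chosen in Step 4. Put
\[
m=k+1,\qquad
\B=\Big\{(z_0,\dots,z_k):\ \sum_i\rho(z_i)<20(k+1)\Big\}.
\]
Suppose that $\B\times X\subset M$. We apply the preceding results
with $z_0\in D$ and $Y=D^k\times X$. Let $c$ be the constant of
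Proposition~\ref{prop-limit}. We have to bound it from below.

\medskip
\noindent{\sc Step 1: One relation in many coordinates.} Let
$A\subset D$ and $f$ be as in Lemma~\ref{lem-annulus}. For $J\in\N$
let $\kappa_J:A\to A$ be the covering which preserves $\rho$ and
multiplies the polar angle by $J$. Let $1\le r\le k$, and let
\[
w=W_1(z_1)\cdots W_k(z_k),
\]
where the $W_i\in C_c^\infty(D)$ are non-negative and $W_i=1$ on $A$
for $i\le r$. We claim that there is an integer $\Lambda\ge2$, {\it
depending only on $A$ and $f$}, such that
\begin{equation}\label{eq-many}
\frac1r\sum_{i=1}^r\zeta_v\big(w\cdot f(\kappa_Jz_i)\big)
\le3\Lambda\big(\zeta_{\Lambda v}(w)-\zeta_v(w)\big)
\qquad\text{whenever }\ v=\frac rJ\le\frac1\Lambda .
\end{equation}

For a function $F$ on $A$ put $F^J=J^{-1}F\circ\kappa_J$. Since
$\kappa_J$ multiplies the area form by $J$, the flow of $F^J$ is the
lift of the flow of $F$. Hence the height function of $K^J$ is
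$\sum\beta_jF_j^J$. For the same reason, each $(G_s\circ\psi_s)^J$ is
the composition of $G_s^J$ with an element of $\Ham_c(A)$.

Choose an integer $b_0\ge1$ which bounds $|\partial_qK_\lambda|$ and
all $|\beta_jF_j|$, and put $\Lambda=5Nb_0$. On $Y$ consider
\[
\widehat K_\lambda=\sum_{i=1}^rK^J_\lambda(z_i,q),\qquad
\widehat F_j=\sum_{i=1}^rF^J_j(z_i).
\]
These functions commute with $w$. Under the flow of $\widehat K$ the
coordinates $z_i$ move independently, and their contributions to
$\dot p$ add up. So the height function of $\widehat K$ is
$\sum\beta_j\widehat F_j$. Proposition~\ref{prop-graph} applies with
$e=0$, $b=b_0v$ and $S=\Lambda v$.

For fixed $j$, the functions $wF_j^J(z_i)$, $i=1,\dots,r$, commute with
each other. Hence $\zeta_v(w\widehat F_j)=\sum_i\zeta_v(wF^J_j(z_i))$.
The terms coming from $G_s$ and $-G_s\circ\psi_s$ cancel by
invariance, because $\Ham_c(A)$, acting on $z_i$, preserves $w$. Thus
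the left-hand side of \eqref{eq-graph} equals
\[
\frac vr\sum_{i=1}^r\zeta_v\big(w\cdot f(\kappa_Jz_i)\big),
\]
and \eqref{eq-many} follows. By Lemma~\ref{lem-mono}(ii), the claim
remains true if $\Lambda$ is increased.

\medskip
\noindent{\sc Step 2: The densities.} Choose the following
non-negative smooth functions on $D$, independently of $k$.
\begin{itemize}
\item $W\le1$ is radial, equals $1$ on $\{2\le\rho\le4\}$, has compact
support in $\{1<\rho<5\}$, and is monotone in $\rho$ on either side of
$[2,4]$.
\item $W'\le1$ is radial, equals $1$ on $\{1\le\rho\le5\}$, and has
compact support in $D(6)$.
\item $h$ is radial, has compact support in $\{2<\rho<3\}$, and has
integral $1$.
\item $g$ has compact support in a disc contained in $\{3<\rho<4\}$,
and has integral $1$. It is the image under an element of $\Ham_c(D)$
of a radial function $\gamma(\rho)$, where $\gamma$ is convex and
vanishes on $[1/2,\infty)$.
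\end{itemize}
Put $\oW=W/\int W$ and $\oW'=W'/\int W'$. Both integrals are at most
$6$.

Let $V$ be the constant for which
$\mean{g_0\otimes\dots\otimes g_k}=V\prod\int g_i$ for all
$g_i\in C^0_c(D)$, and put
\[
Z(g_0,\dots,g_k)=V^{-1}\zeta(g_0\otimes\dots\otimes g_k).
\]
In each argument $Z$ is continuous, invariant under $\Ham_c(D)$, and
linear on commuting smooth functions. Moreover, $Z$ is symmetric.
Indeed, a permutation of the coordinates lies in the connected group
$U(k+1)$, so on $D^{k+1}$ it agrees with an element of $\Ham_c(\B)$.
We abbreviate
\[
Z[g_0,g_1]=Z(g_0,g_1,\oW,\dots,\oW),\qquad
d(v)=Z[\theta_v,\oW],\qquad d'(v)=Z[\theta_v,\oW'] .
\]
By Lemma~\ref{lem-mono}(ii) and Proposition~\ref{prop-limit}(i), the
functions $d$ and $d'$ are non-decreasing, and both tend to $c$ as
$v\to0$.

We claim that
\begin{equation}\label{eq-dust}
Z[\theta_v,\,g\circ\kappa_J]\le d(1/J)\qquad
\text{for } v\le1,\ J\in\N .
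\end{equation}
Since $\gamma(\rho)=\int_0^1\max(x-\rho,0)\gamma''(x)\,dx$, we can
write $\gamma(\rho)=\int_0^1\theta_x\,d\nu(x)$ with a probability
measure $\nu$. The function $g\circ\kappa_J$ is a sum of $J$ functions
with disjoint supports. Each of them is carried by an element of
$\Ham_c(D)$ to
\[
\gamma(J\rho)=J^{-1}\int_0^1\theta_{x/J}\,d\nu(x).
\]
Using the symmetry of $Z$ and parts (ii) and (iii) of
Lemma~\ref{lem-mono}, we get
\[
Z[\theta_v,\,g\circ\kappa_J]=\int_0^1Z[\theta_v,\theta_{x/J}]\,d\nu(x)
\le Z[\theta_v,\theta_{1/J}]\le Z[\oW,\theta_{1/J}]=d(1/J).
\]
This proves \eqref{eq-dust}.

\medskip
\noindent{\sc Step 3: Comparing the scales.} Fix one integer
$\Lambda$ for which \eqref{eq-many} holds for both pairs
\[
(A,f)=\big(\{2<\rho<4\},\ h-g\big)\qquad\text{and}\qquad
(A,f)=\big(\{1<\rho<5\},\ \oW-h\big).
\]
It does not depend on $k$. Let $v\le1/\Lambda$ be the reciprocal of an
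integer.

For the first pair take $r=k$, $J=k/v$ and $w=W\otimes\dots\otimes W$.
We have $h\circ\kappa_J=h$, and the supports of $h$ and
$g\circ\kappa_J$ are disjoint. By symmetry, all $k$ terms on the left
of \eqref{eq-many} are equal. Dividing by $V(\int W)^{k-1}$ and using
\eqref{eq-dust}, we obtain
\[
Z[\theta_v,h]-d(v/k)\le18\Lambda\big(d(\Lambda v)-d(v)\big).
\]
For the second pair take $r=1$, $J=1/v$ and
$w=W'\otimes W\otimes\dots\otimes W$. Now $f\circ\kappa_J=f$, and in
the same way
\[
d(v)-Z[\theta_v,h]\le18\Lambda\big(d'(\Lambda v)-d'(v)\big).
\]
The sum of these inequalities is
\begin{equation}\label{eq-scales}
d(v)-d(v/k)\le
18\Lambda\big(d(\Lambda v)-d(v)+d'(\Lambda v)-d'(v)\big).
\end{equation}

\medskip
\noindent{\sc Step 4: Summation.} Put $L=72\Lambda$ and
$k=\Lambda^L$. Add up \eqref{eq-scales} for $v=\Lambda^{-j}$,
$j=1,2,\dots$ Both sides telescope, and we get
\[
\sum_{j=1}^L\big(d(\Lambda^{-j})-c\big)\le
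18\Lambda\big(d(1)+d'(1)-2c\big).
\]
Each term on the left is at least $d(1/k)-c$. Hence
$4(d(1/k)-c)\le d(1)+d'(1)-2c$, that is,
\[
c\ge2d(1/k)-\frac{d(1)+d'(1)}2 .
\]
The numbers $d(1/k)$, $d(1)$ and $d'(1)$ are the ratios $r_1,r_2,r_3$
for the functions
\[
u_1=\theta_{1/k}\otimes\oW^{\otimes k},\qquad
u_2=\theta_1\otimes\oW^{\otimes k},\qquad
u_3=\theta_1\otimes\oW'\otimes\oW^{\otimes(k-1)} .
\]
The theorem now follows from Proposition~\ref{prop-limit}(ii). \qed

\section{Auxiliary results}\label{sec-aux}

\subsection{Properties (Q1) and (Q2)}\label{subsec-aux-tau}

The first assertions of (Q1) are immediate from the definition of
$\tau$. The last one holds because functions with disjoint supports
commute.

In the situation of (Q2), the functions $g\circ\Phi$, with $g$ smooth
and compactly supported in $Q$, are smooth on $M$ and commute with
each other. So $g\mapsto\zeta(g\circ\Phi)$ is a positive linear
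functional of norm at most $1$. The Riesz theorem gives $\nu$, and the
first formula extends to all $g$ vanishing at infinity by continuity.
The number $\nu(Q')$ is the supremum of $\zeta(g\circ\Phi)$ over smooth
$0\le g\le1$ with compact support in $Q'$. Each such $g\circ\Phi$ is
admissible in the definition of $\tau(\Phi^{-1}(Q'))$. Conversely, any
admissible $f$ is dominated by such a function $g\circ\Phi$, since
$\Phi(\supp f)$ is a compact subset of $Q'$. This proves the second
formula. \qed

\subsection{Proof of Lemma \ref{lem-annulus}}
\label{subsec-aux-annulus}

We use two classical facts about the open annulus $A$. The first is
Banyaga's theorem \cite{Ban}: the kernel of the Calabi homomorphism
$\Ham_c(A)\to\R$, which sends the time-one map of $H$ to
$\int_0^1\!\int_AH_t\,\omega\,dt$, is a simple group. The second is
that $\Ham_c(A)$ is simply connected. Indeed, the identity component
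of the group of compactly supported diffeomorphisms of $A$ is weakly
contractible \cite{ES}. By Moser's argument, so is its area-preserving
counterpart. The group $\Ham_c(A)$ is the kernel of the flux
homomorphism from the latter group to $\R$. It is a retract of that
group, since the flux has a continuous section.

Write $\varphi_F$ for the time-one map of $F\in C_c^\infty(A)$.
Consider all elements $\varphi_{G\circ\psi}\,\varphi_{-G}$, where
$G\in C_c^\infty(A)$ and $\psi\in\Ham_c(A)$. They lie in the kernel of
the Calabi homomorphism, not all of them are trivial, and they form a
set which is closed under conjugation and inversion. Hence every
element of the kernel is a product of them. This applies to
$\varphi_f$. So there is a list $F_1,\dots,F_N$ of the required form
with
\[
\varphi_{-F_N}\circ\dots\circ\varphi_{-F_1}=\mathrm{id}.
\]
In other words, the flow $h_q$, $q\in[0,N]$, of the Hamiltonian
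$-\sum\beta_j(q)F_j$ is a loop.

Choose a smooth, compactly supported homotopy $h_{q,\lambda}$ in
$\Ham_c(A)$ with $h_{q,0}=\mathrm{id}$, $h_{q,1}=h_q$, and
$h_{q,\lambda}=\mathrm{id}$ for $q$ near $0$ and $N$. Let
$K_\lambda(\cdot,q)$ be the compactly supported Hamiltonian of the path
$\lambda\mapsto h_{q,\lambda}$, and let $E$ be its height function.
The time-one map of $K$ acts on the coordinates $(q,y)$ by
$(q,y)\mapsto(q,h_q(y))$. It takes the characteristics of $\{p=0\}$,
along which $y$ is constant, to the characteristics of $\{p=E\}$. The
latter are flow lines of the Hamiltonian $p-E$. Hence $-E(\cdot,q)$
generates the path $h_q$. Since $E$ has compact support, we conclude
that $E=\sum\beta_jF_j$. \qed

\section{Discussion and open problems}\label{sec-disc}

All our examples have an irrational symplectic class, and we do not
settle the following question.

\begin{question}
Does the standard torus $\T^{2n}$, $n\ge2$, carry a Calabi
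quasi-morphism, or a non-zero stable one?
\end{question}

Our method does give some information in the rational case. In
Example~\ref{ex-four} let $\lambda=r/s$ be a fraction in lowest terms.
Then one can achieve $\epsilon=1/s$. The proof of \eqref{eq-defect}
shows that every Calabi quasi-morphism for $\omega_\lambda$ has defect
at least $\mathrm{const}\cdot s$. So no construction can work, with
bounded defect, for all rational $\lambda$ near $1$.

The constant $n_0$ comes from the relations of
Lemma~\ref{lem-annulus}. We have not computed it, and the value
produced by the proof is very large.

\begin{question}
Does Theorem~\ref{thm-stable} hold for all irrational tori? What is
the smallest $m$ for which Theorem~\ref{thm-local} holds?
\end{question}

Stability cannot simply be dropped from Theorem~\ref{thm-stable},
because $\cG(M)$ always carries a non-zero homogeneous quasi-morphism
\cite{She}. One may try to replace it by the Lipschitz property with
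respect to Hofer's metric. Our proof does not cover this case, since
it relies on the monotonicity of $\zeta$ throughout.

\begin{question}
Is there a closed symplectic manifold $M$ of positive dimension such
that every Hofer-Lipschitz homogeneous quasi-morphism on $\cG(M)$
vanishes?
\end{question}

Finally, bracket-continuity enters the proof of
Theorem~\ref{thm-gleason} only once, to show that $\zeta$ is linear at
large scales.

\begin{question}
Is every symplectic quasi-state on an irrational torus of large
dimension linear?
\end{question}

\begin{thebibliography}{99}

\bibitem{Aar} J.~F.~Aarnes, {\it Quasi-states and quasi-measures},
Adv. Math. {\bf 86} (1991).

\bibitem{Ban} A.~Banyaga, {\it Sur la structure du groupe des
diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment.
Math. Helv. {\bf 53} (1978).

\bibitem{CGHMS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak,
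S.~Seyfaddini, I.~Smith, {\it Quantitative Heegaard Floer cohomology
and the Calabi invariant}, Forum Math. Pi {\bf 10} (2022).

\bibitem{ES} C.~J.~Earle, A.~Schatz, {\it Teichm\"uller theory for
surfaces with boundary}, J. Differential Geom. {\bf 4} (1970).

\bibitem{Edt} O.~Edtmair, {\it Packing stability and the subleading
asymptotics of symplectic Weyl laws}, preprint, 2025.

\bibitem{Ent} M.~Entov, {\it Quasi-morphisms and quasi-states in
symplectic topology}, Proceedings of the ICM, Seoul, 2014;
arXiv:1404.6408.

\bibitem{EP-qmm} M.~Entov, L.~Polterovich, {\it Calabi quasimorphism
and quantum homology}, Int. Math. Res. Not. (2003), no.~30.

\bibitem{EP-qst} M.~Entov, L.~Polterovich, {\it Quasi-states and
symplectic intersections}, Comment. Math. Helv. {\bf 81} (2006).

\bibitem{EPZ} M.~Entov, L.~Polterovich, F.~Zapolsky, {\it
Quasi-morphisms and the Poisson bracket}, Pure Appl. Math. Q. {\bf 3}
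(2007); arXiv:math/0605406.

\bibitem{EV} M.~Entov, M.~Verbitsky, {\it Unobstructed symplectic
packing for tori and hyperk\"ahler manifolds}, J. Topol. Anal. {\bf 8}
(2016); numbering as in arXiv:1412.7183.

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, {\it Spectral
invariants with bulk, quasi-morphisms and Lagrangian Floer theory},
Mem. Amer. Math. Soc. {\bf 260} (2019).

\bibitem{Gle} A.~M.~Gleason, {\it Measures on the closed subspaces of
a Hilbert space}, J. Math. Mech. {\bf 6} (1957).

\bibitem{Han} J.~Han, {\it Distribution of values at tuples of integer
vectors under symplectic forms}, arXiv:2511.01184.

\bibitem{Kot} D.~Kotschick, {\it Stable length in stable groups}, in:
Groups of diffeomorphisms, Adv. Stud. Pure Math. {\bf 52} (2008).

\bibitem{LM} F.~Lalonde, D.~McDuff, {\it Hofer's $L^\infty$-geometry:
energy and stability of Hamiltonian flows, II}, Invent. Math.
{\bf 122} (1995).

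\bibitem{Ost} Y.~Ostrover, {\it Calabi quasi-morphisms for some
non-monotone symplectic manifolds}, Algebr. Geom. Topol. {\bf 6}
(2006).

\bibitem{PR} L.~Polterovich, D.~Rosen, {\it Function theory on
symplectic manifolds}, CRM Monograph Series {\bf 34}, Amer. Math.
Soc., 2014.

\bibitem{PS} L.~Polterovich, E.~Shelukhin, {\it Lagrangian
configurations and Hamiltonian maps}, Compos. Math. {\bf 159} (2023).

\bibitem{Py1} P.~Py, {\it Quasi-morphismes et invariant de Calabi},
Ann. Sci. \'Ecole Norm. Sup. {\bf 39} (2006).

\bibitem{Py2} P.~Py, {\it Quasi-morphismes de Calabi et graphe de Reeb
sur le tore}, C. R. Math. Acad. Sci. Paris {\bf 343} (2006).

\bibitem{Rat} M.~Ratner, {\it Raghunathan's topological conjecture and
distributions of unipotent flows}, Duke Math. J. {\bf 63} (1991).

\bibitem{She} E.~Shelukhin, {\it The action homomorphism,
quasimorphisms and moment maps on the space of compatible almost
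complex structures}, Comment. Math. Helv. {\bf 89} (2014).

\bibitem{Ush} M.~Usher, {\it Deformed Hamiltonian Floer theory,
capacity estimates and Calabi quasimorphisms}, Geom. Topol. {\bf 15}
(2011).

\bibitem{Zap} F.~Zapolsky, {\it Hofer-continuous quasi-morphisms on
Liouville manifolds}, arXiv:2509.23277.

\end{thebibliography}

\end{document}
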